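\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ms}{\mathscr}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\euc}{{\rm euc}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Scalar-flat K\"ahler ALE metrics in every K\"ahler class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every K\"ahler class on a minimal ALE K\"ahler surface contains a scalar-flat K\"ahler ALE metric, as conjectured by Han and Viaclovsky. The same holds for ALE K\"ahler manifolds of Fano type in all dimensions. In particular, each affine deformation of $\ms O(-n)$, $n\ge3$, carries such metrics of any prescribed real mass. We also show that the statement fails on an iterated blowup of $\CC^2$.
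\end{abstract}
\maketitle

\section{Introduction}

The line bundle $\ms O(-n)$ over $\CP^1$ carries LeBrun's scalar-flat K\"ahler metric \cite{LB88}, which is asymptotically locally Euclidean (ALE) and has negative mass for $n\ge3$. By a twistor method, Honda \cite{Hon13} deformed it in a one-parameter family in which the complex surface becomes affine. He later showed that every affine $\CC$-bundle over $\CP^1$ of negative degree admits some ALE scalar-flat K\"ahler metric \cite{Hon14}. Metrics on minimal resolutions of other quotient singularities were found in \cite{CS04,LV19}, and Han and Viaclovsky \cite{HV19} proved that existence persists under small deformations.

The closest earlier work on the global problem is \cite{HV20}. There Han and Viaclovsky proved a compactness theorem on minimal surfaces under a non-collapsing assumption, and deduced existence in all K\"ahler classes for some special groups at infinity. They conjectured that existence holds for all groups, all complex structures in the versal family, and all K\"ahler classes. Uniqueness within a class was recently proved by Yao \cite{Yao}. The purpose of this paper is to prove the existence conjecture, and to examine how far it extends beyond minimal surfaces.

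We call a complete K\"ahler manifold $(X,\omega)$ of complex dimension $m\ge2$ {\em ALE of order $\tau$} if, outside a compact set, it is identified with an end of $\CC^m/\Gamma$ in such a way that the metric and the complex structure differ from the Euclidean ones by $O(r^{-\tau})$, each derivative gaining a factor $r^{-1}$. Here $\Gamma\subset{\rm U}(m)$ is finite and acts freely off the origin. We always assume $\tau>\max(3/2,m-1)$. A {\em K\"ahler class} is the class in $H^2(X,\RR)$ of such a metric. By \cite{HRS}, $X$ is a resolution of an affine variety $X_{\rm aff}$ with isolated quotient singularities. We say that $X$ is {\em of Fano type} if there is an effective $\QQ$-divisor $D$ such that $(X,D)$ is Kawamata log terminal (klt) and $-(K_X+D)$ has non-negative degree on every compact curve.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be an ALE K\"ahler manifold of order $\tau$ and of Fano type. Then there is a smooth function $\vp$ such that $\omega+\ddb\vp$ is a scalar-flat K\"ahler metric which is ALE, in the same coordinates, of every order less than $\min(\tau,2m-2)$. In particular, every K\"ahler class contains a scalar-flat K\"ahler ALE metric in each of the following cases:
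\begin{enumerate}
\item[\em (i)] $X$ is a minimal surface;
\item[\em (ii)] $K_X$ has non-negative degree on all compact curves;
\item[\em (iii)] $X$ is a toric resolution of a cyclic quotient singularity.
\end{enumerate}
\end{theorem}
\noindent
Case (i) is the conjecture, and it is a special case of (ii). In case (ii) the pullback of $K_{X_{\rm aff}}$ is $K_X+D$ with $D$ effective by the negativity lemma, and $(X,D)$ is klt because quotient singularities are. In case (iii) one subtracts from the toric boundary a small relatively ample divisor whose support is the whole boundary.

On the 4-manifold $\ms O(-n)$ we obtain the following global form of Honda's theorems.

\begin{theorem}\label{thm:aff}
Let $n\ge3$, and let $X$ be an affine $\CC$-bundle over $\CP^1$ of degree $-n$ which is not a line bundle, for instance the affine surface of \cite{Hon13}. Then every element of $H^2(X,\RR)\simeq\RR$ contains a scalar-flat K\"ahler ALE metric, and the masses of these metrics take every real value.
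\end{theorem}

It is natural to ask whether the hypothesis in Theorem \ref{thm:main} can be dropped. It cannot. For an ALE K\"ahler surface, let $N$ be the negative part of the relative Zariski decomposition of $-K_X$. This is the effective $\QQ$-divisor with compact support such that $-(K_X+N)$ has non-negative degree on all compact curves and degree zero on the components of $N$. Let $b(X)$ be its largest coefficient, with $b(X)=0$ if $N=0$.

\begin{theorem}\label{thm:surf}
For an ALE K\"ahler surface $X$ the following holds.
\begin{enumerate}
\item[\em (i)] If $b(X)<1$, every K\"ahler class contains a scalar-flat K\"ahler ALE metric.
\item[\em (ii)] If $b(X)>1$, there is a non-empty open set of K\"ahler classes which contain no such metric. This occurs for an eleven-fold blowup of $\CC^2$.
\end{enumerate}
\end{theorem}
\noindent
We do not settle the borderline case $b(X)=1$.

In Section \ref{s:pre} we collect some tools. In Section \ref{s:exist} we prove Theorems \ref{thm:main} and \ref{thm:aff} along a non-compact version of Chen's continuity path \cite{Ch18}. The estimates of Chen and Cheng \cite{CC} control a region of fixed size, so the main task is to show that the non-Euclidean part of a solution cannot become large. For this we combine a subharmonic function, built from a gradient quantity which appears in \cite{CC}, with the convexity of the K-energy due to Berman and Berndtsson \cite{BB}. Convexity along compactly supported geodesics on ALE manifolds is also used in \cite{Yao}. In Section \ref{s:non} we prove Theorem \ref{thm:surf}. The obstruction is a non-compact analogue of Odaka's theorem \cite{Od} that singularities which are not log canonical destabilize, and we detect it by a deformation to the normal cone as in \cite{RT}.

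\vspace{3mm}\noindent{\bf Notation.}
We write $\omega_\euc=\ddb|z|^2$, extend $r=|z|$ to a smooth function $r\ge1$ on $X$, and put $B_R=\{r<R\}$. The exceptional set of $X\to X_{\rm aff}$ is $E$. We put $\theta=\Ric(\omega)$, $\omega_\vp=\omega+\ddb\vp$, $\Delta_\vp=\tr_\vp\ddb$ and $S(\alpha)=\tr_\alpha\Ric(\alpha)$. We fix a cut-off function $\eta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The letters $C$, $A$ and $c_0$ denote positive constants which may change from line to line.

\section{Preliminaries on ALE K\"ahler manifolds}\label{s:pre}
\subsection{Weights and holomorphic sections}

\begin{lemma}\label{lem:psi}
{\rm (i)} There is a function $\psi\le\log r$, smooth off $E$ and equal to $-\infty$ on $E$, such that $\psi-\log r-r^{-3/2}$ is constant outside a compact set and $\ddb\psi\ge c_0r^{-7/2}\omega$. In particular $|\theta|\,\omega\le A\,\ddb\psi$.

{\rm (ii)} If $X$ is of Fano type, there is a quasi-plurisubharmonic function $\psi'$, equal to $A\psi$ outside a compact set, such that $\theta+\ddb\psi'\ge0$ and $e^{-\psi'}\in L^{p_0}_{\rm loc}$ for some $p_0>1$.
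\end{lemma}

\begin{proof}
(i) As $\tau>3/2$, the function $\log r+r^{-3/2}$ satisfies the Hessian inequality outside a compact set. By \cite{CM}, the 1-convex manifold $X$ has a strictly plurisubharmonic (psh) function $\psi_0$ which is smooth off $E$ and equal to $-\infty$ on $E$. On a fixed annulus, take the regularized maximum of $\log r+r^{-3/2}$ and $\delta\psi_0+{\rm const}$. For small $\delta$ we can arrange that the second function is the larger one on the inner boundary and the smaller one on the outer boundary. Then subtract a constant.

(ii) Since $X_{\rm aff}$ is $\QQ$-factorial, there is an effective exceptional divisor $Z$ with $-Z$ relatively ample. For small rational $\delta>0$, the divisor $D'=D+\delta Z$ is klt near $E$, and $-(K_X+D')$ is relatively ample. So near $E$ there is a function $\psi_1=\log|s_{D'}|^2+{\rm smooth}$ with $\theta+\ddb\psi_1\ge0$ and $e^{-\psi_1}\in L^{p_0}$. Take $\max(\psi_1-C,A\psi)$ with $C$ large, and extend it by $A\psi$.
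\end{proof}

\begin{lemma}\label{lem:sec}
Let $\ms L$ be $\ms O$, $K$ or $K^{-1}$. There is $d_0$ such that every $\Gamma$-invariant section $\sigma_0$ of $\ms L$ on $\CC^m$, whose coefficient is a homogeneous polynomial of degree $d\ge d_0$, is the leading term of a holomorphic section $\sigma$ on $X$. That is, $\nabla^j(\sigma-\sigma_0)=o(r^{d-j})$ for all $j$.
\end{lemma}

\begin{proof}
Cutting off $\sigma_0$ gives a smooth section $\sigma_1$, vanishing near $E$, with $\db\sigma_1=O(r^{d-1-\tau})$. Put $k=2d+2m-3/2$. For large $d$ the curvature of $\ms L\otimes K^{-1}$ with the weight $e^{-k\psi}$ is at least $\ddb\psi$. Since $\tau>3/2$, the integral $\int|\db\sigma_1|^2r^{7/2}e^{-k\psi}$ is finite. The H\"ormander--Demailly theorem \cite[Chapter VIII]{Dem} gives $v$ with $\db v=\db\sigma_1$ and $\int|v|^2e^{-k\psi}<\infty$. Elliptic estimates on annuli give $\nabla^jv=O(r^{d-3/4-j})$, and we put $\sigma=\sigma_1-v$.
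\end{proof}

\subsection{Convexity of the K-energy}

\begin{lemma}\label{lem:cpt}
There is a projective manifold $Y\supset X$ such that, for every $\rho$, each K\"ahler form on $X$ agrees on $B_\rho$ with a K\"ahler form on $Y$.
\end{lemma}

\begin{proof}
By \cite[Section 2]{HRS}, $X$ is the complement of a divisor in a projective orbifold with $H^2(\ms O)=0$. A multiple of this divisor defines a morphism which is an embedding near the divisor. Let $Y$ be a resolution of the orbifold. Correcting the Fubini--Study potential by small multiples of the exceptional divisors at infinity, we get an exhaustion function $h$ on $X$ such that $\ddb h$ extends smoothly to $Y$ and is positive outside a compact subset of $X$.

Let $\alpha$ be a K\"ahler form on $X$. As $H^2(S^{2m-1}/\Gamma,\RR)=0$, its class extends to $Y$, where it is represented by a closed $(1,1)$-form $\alpha_Y$. As $X_{\rm aff}$ has rational singularities, $H^1(X,\ms O)=0$, so $\alpha=\alpha_Y+\ddb g$ on $X$. Choose large radii $\rho_2>\rho_1>\rho$ with $\max_{r=\rho_1}h<\min_{r=\rho_2}h$. For suitable large $A$ and $C$, replace $g$ by its regularized maximum with $Ah-C$ between these radii, and by $Ah-C$ beyond them.
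\end{proof}

Let $\chi$ be zero or a K\"ahler form on $X$, and let $\lambda$ be a constant. For a K\"ahler form $\alpha$ put
\[
P(\alpha)=S(\alpha)-\tr_\alpha\chi+m\lambda .
\]
For K\"ahler forms $\alpha_t=\alpha_0+t\,\ddb f$ $(0\le t\le1)$ with $f$ compactly supported, the twisted K-energy is
\[
\ms M(\alpha_0,\alpha_1)=-\int_0^1\!\int_XfP(\alpha_t)\,\alpha_t^m\,dt=-\ms M(\alpha_1,\alpha_0).
\]
Fix $\kappa>0$ so small that $b_\rho:=-\kappa\rho^2\eta(2r/\rho)$ satisfies $\ddb b_\rho\ge-\omega/4$ for all large $\rho$.

\begin{lemma}\label{lem:conv}
Suppose that $P(\alpha_1)=0$, that $f=0$ and $\alpha_1\ge\omega/2$ on $\{r\ge\rho/2\}$, and that $f\le\kappa\rho^2$. Then $\ms M(\alpha_0,\alpha_1)\le0$. Moreover there is a function $v$, vanishing on $\{r\ge\rho\}$, with the following properties:
\begin{enumerate}
\item[\em (i)] $\inf f\le v\le f$ and $\int vP(\alpha_0)\,\alpha_0^m\ge0$;
\item[\em (ii)] $\int(f-v)\,\alpha_0^m\ge\frac1{m+1}\int i\partial f\wedge\db f\wedge\alpha_1^{m-1}$;
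\item[\em (iii)] if $u$ is $\alpha_0$-psh and supported in $B_\rho$, with $u\le0$ and $u\le f+a$ for a constant $a\ge0$, then $v\ge-a$ on $\{u=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\alpha_0$ and $\chi$ from $B_{2\rho}$ to $Y$ by Lemma \ref{lem:cpt}. Let $f_t$ be the weak geodesic on $Y$ from $0$ to $f$ \cite{Ch00}, and put $v=\dot f_0$. The geodesic is $C^1$, is convex in $t$, and dominates every subgeodesic with smaller boundary values. The subgeodesics $t\inf f$ and $f+b_\rho$ give $\inf f\le v\le f$, and show that $f_t=0$ outside $B_\rho$. The subgeodesic $u-ta$ gives (iii).

The Monge--Amp\`ere energy is affine along $f_t$, so
\[
\int v\,\alpha_0^m=\frac1{m+1}\sum_{j=0}^m\int f\,\alpha_0^j\wedge\alpha_1^{m-j}.
\]
Integration by parts gives (ii).

Finally, the functional on $Y$ with differential $-\int\dot f\,P(\alpha)\alpha^m$ is the sum of the K-energy, the $\chi$-energy and a multiple of the Monge--Amp\`ere energy. It is convex along $f_t$ and lies above its tangent lines at the two endpoints, by \cite[Theorem 1.1, Lemma 3.5]{BB} and \cite{Ch00b}. Hence
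\[
-\int vP(\alpha_0)\alpha_0^m\le\ms M(\alpha_0,\alpha_1)\le-\int\dot f_1P(\alpha_1)\alpha_1^m .
\]
The last integral is zero because $\dot f_1$ vanishes outside $B_\rho$.
\end{proof}

\section{Existence of scalar-flat metrics}\label{s:exist}
In this section $X$ is of Fano type.

\subsection{The continuity path}
Fix $\Lambda>0$ with $\theta+\Lambda\omega\ge\omega$. For $0\le s<1$ put
\[
\lambda=(1-s)\Lambda,\qquad\chi=(1-s)\theta+\lambda\omega,
\]
so that $\chi$ is a K\"ahler form. For $\omega_\vp>0$ put
\[
F=\log(\omega_\vp^m/\omega^m),\qquad G=F-\lambda\vp .
\]
Then $P(\omega_\vp)=s\tr_\vp\theta-\Delta_\vp G$, and we study the equation
\begin{equation}\label{eq}
\Delta_\vp G=s\tr_\vp\theta .
\end{equation}
For $s=0$ it is solved by $\vp=0$. For $s=1$ it would say that $\omega_\vp$ is scalar-flat. By a {\em solution} we mean one in the space
\[
\ms V=\{\vp\in L^{2m/(m-1)}\mid d\vp\in H^k\},
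\]
where $k$ is a fixed large integer. A solution is smooth, and it tends to zero at infinity together with its first four derivatives.

We use a small constant $\ve$ and a large constant $r_0$, both depending only on $(X,\omega)$. Conditions on them appear in the proofs below. We call $R\ge r_0$ a {\em regular radius} of a solution if
\[
\ms N:=|\ddb\vp|+|G|+|d\vp|/r\le\ve\quad\text{on }\{r\ge R\}.
\]
Every solution has a regular radius. Our main estimate is the following.

\begin{proposition}\label{prop:key}
There is a number $R_0$ which is a regular radius of every solution of \eqref{eq}, for all $0\le s<1$.
\end{proposition}

\subsection{Estimates in terms of a regular radius}
In this subsection $R$ is a regular radius of a solution, $L=\lambda R^2$, and $c$ is the value of $\vp$ at some point of $\{r=R\}$. Constants do not depend on $s$, $\vp$ or $R$.

\begin{lemma}\label{lem:reg}
Put $\ell=\min(r(x),\lambda^{-1/2})$. Suppose that, on a ball of radius $c_0\ell$ around $x$, the functions $G$ and $\lambda\vp$ are bounded and $\omega_\vp$ is uniformly equivalent to $\omega$. Then the $j$-th derivatives of $\omega_\vp$, $G$ and $\lambda\vp$ at $x$ are $O(\ell^{-j})$.
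\end{lemma}

\begin{proof}
Rescale the ball to unit size. The Krylov--Safonov estimate bounds a H\"older norm of $G$. The function $\lambda\vp$ is bounded and has bounded Laplacian. So $F$ is bounded in a H\"older norm. By \cite{W}, a psh function with bounded Laplacian and positive H\"older Monge--Amp\`ere density satisfies an interior $C^{2,\alpha}$ estimate. We apply this to a bounded local potential of $\omega_\vp$, and conclude by Schauder estimates.
\end{proof}

\begin{lemma}\label{lem:out}
On $\{r\ge R\}$ we have $|\lambda\vp|\le C$, $|\vp-c|\le C\ve r^2$ and $|G|\le C(R/r)^{3/2}$. Moreover
\begin{equation}\label{Lp}
\|\nabla^2\vp\|_{L^{3m/2}(r\ge2R)}+\|d\vp\|_{L^{6m}(r\ge2R)}\le CR^{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
The first two estimates follow from $\ms N\le\ve$. For small $\ve$ and large $r_0$ we have $\Delta_\vp r^{-3/2}\le-c_0r^{-7/2}$ on $\{r\ge R\}$, so the third follows from the maximum principle.

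Let $a^{i\bar j}$ be the average over $0\le t\le1$ of the inverse of $\omega_{t\vp}$. Then $a^{i\bar j}\vp_{i\bar j}-\lambda\vp=G$. The same barrier gives $\vp=O(r^{-3/2})$, with a constant depending on the solution. Put $p=3m/2$. The function $u=c+(1-\eta(r/R))(\vp-c)$, lifted to $\RR^{2m}$ and extended by $c$, therefore lies in $W^{2,p}$. It satisfies
\[
|\Delta_\euc u-\lambda u|\le C\ve\,(|\nabla^2u|+|du|/r)+C\min\{1,(R/r)^{3/2}\}.
\]
The Calder\'on--Zygmund inequality $\|\nabla^2u\|_p\le C\|\Delta_\euc u-\lambda u\|_p$ holds uniformly in $\lambda\ge0$. Since $p<2m$, the Hardy and Sobolev inequalities bound $\|du/r\|_p$ and $\|du\|_{6m}$ by $C\|\nabla^2u\|_p$. For small $\ve$ we can absorb the first term on the right, and \eqref{Lp} follows.
\end{proof}

\begin{lemma}\label{lem:in}
On $B_R$ we have
\begin{equation}\label{in1}
|G|+|\lambda\vp|\le C(1+\log R-\psi),\qquad\vp\le c+CR^2 .
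\end{equation}
With constants depending also on an upper bound for $L$, we have on $B_R$
\begin{equation}\label{in2}
e^F\le CR^A(1+e^{-\psi'}),\qquad\vp\ge c-CR^3 .
\end{equation}
\end{lemma}

\begin{proof}
The functions $\pm G+A\psi$ are $\Delta_\vp$-subharmonic, so $|G|\le\ve+A(\log R-\psi)$. At an interior maximum of $\lambda\vp+A(\psi-\log R)$ we have $\ddb\vp\le0$. Hence $F\le0$ and $\lambda\vp\le-G$ there, so this maximum is at most $\ve$. On $\{r=R\}$ the function is bounded by Lemma \ref{lem:out}. Arguing in the same way at a minimum of $\lambda\vp-A(\psi-\log R)$, we obtain the first estimate in \eqref{in1}.

There is a smooth function of size $O(r^2)$ whose $\omega$-Laplacian is at least $m$. Indeed, add to $2r^2$ the Green potential of a compactly supported function. Since $\Delta_\omega\vp\ge-m$, the second estimate follows from the maximum principle.

The function $G+s\psi'$ is also $\Delta_\vp$-subharmonic, and $\lambda\vp\le C(1+L)$ by what we have just shown. This gives the first estimate in \eqref{in2}.

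For the last estimate, use Lemma \ref{lem:sec} to choose a holomorphic map $\pi:X\to\CC^m$ whose components have leading terms of the same degree $d$, with no common zero off the origin. Then $\pi$ is proper and generically finite, and $\pi_R=R^{-d}\pi$ maps $B_R$ into a fixed ball $U$. Let $\gamma$ be the density of the push-forward of $R^{-2m}\omega_\vp^m|_{B_R}$ by $\pi_R$. Stokes' theorem and $\ms N\le\ve$ give $\|\gamma\|_1\le C$.

A small negative power of the Jacobian of $\pi$ has integral over $B_R$ bounded by a power of $R$. This is because, on dyadic annuli, the rescaled Jacobians converge to a non-zero holomorphic function. Together with H\"older's inequality and the bound on $e^F$, this gives $\|\gamma\|_{q_1}\le CR^A$ for some $q_1>1$. By interpolation, $\|\gamma\|_q\le CR^m$ for some fixed $q>1$.

By Ko\l odziej's theorem \cite{Ko}, there is a continuous psh function $v$ on $U$ with zero boundary values, such that $(\ddb v)^m$ has density $\gamma$ and $-v\le C\|\gamma\|_q^{1/m}\le CR$. The function $V=R^2v\circ\pi_R+\min_{r=R}\vp$ satisfies $V\le\vp$ on $\partial B_R$ and $\omega_V^m\ge\omega^m+\omega_\vp^m$ on $B_R$. The comparison principle gives $V\le\vp$ on $B_R$.
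\end{proof}

\subsection{A subharmonic function}\label{ss:sub}
From here until the proof of Proposition \ref{prop:key} is complete, we consider a sequence of solutions with regular radii $R\to\infty$. We omit the index and pass to subsequences freely. In particular, either $L$ converges to a finite limit or $L\to\infty$. We rescale the coordinates on the end by $1/R$ and lift to $\CC^m\setminus\{0\}$. Then $R^{-2}\omega$ and the complex structure converge smoothly on compact sets to the Euclidean ones.

\begin{lemma}\label{lem:C2}
For each $\delta>0$, the metrics $\omega_\vp$ are uniformly equivalent to $\omega$ on $\{r\ge\delta R\}$.
\end{lemma}

\begin{proof}
By \eqref{in1}, the functions $F$, $G$ and $\lambda\vp$ are bounded on this set. So it suffices to bound $\tr_\vp\omega$ near each point $z_0$ with $0<|z_0|\le1$ in the rescaled coordinates.

Since $\Gamma$ acts freely at $z_0$, Lemma \ref{lem:sec} provides holomorphic sections $\xi$ of $K_X^{-1}$ and $\sigma$ of $K_X$, and holomorphic functions $q_1,\dots,q_m$, with the following properties. They depend on $R$ and converge smoothly in the rescaled coordinates. None of the limits vanishes at $z_0$, and the limits of the $q_j$ are local coordinates at $z_0$.

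For $q\in\{1,q_1,\dots,q_m\}$ let $g$ be the holomorphic function $\xi\sigma q$, and put
\[
u=G+s\log|\xi|_\omega^2+3\log|g|^2 .
\]
Off $\{g=0\}$ we have $\ddb\log|\xi|_\omega^2=-\theta$, and hence
\begin{equation}\label{ric}
\Delta_\vp u=0,\qquad\Ric(\omega_\vp)=-\ddb u+\chi-\lambda\omega_\vp .
\end{equation}
In an $\omega_\vp$-unitary frame, with $|\nabla u|^2=u_iu_{\bar i}$, the Bochner formula gives
\[
\Delta_\vp\bigl(e^{u/2}|\nabla u|^2\bigr)=e^{u/2}\Bigl(|u_{ij}+\tfrac12u_iu_j|^2+|u_{i\bar j}|^2+\chi_{i\bar j}u_{\bar i}u_j-\lambda|\nabla u|^2\Bigr).
\]
Here the term $-u_{i\bar j}u_{\bar i}u_j$ coming from the Ricci tensor has cancelled against a cross term coming from the factor $e^{u/2}$. Also $\Delta_\vp e^{u/2}=\frac14e^{u/2}|\nabla u|^2$. Therefore
\begin{equation}\label{W}
W:=e^{u/2}(|\nabla u|^2+4\lambda)\quad\text{satisfies}\quad\Delta_\vp W\ge e^{u/2}|u_{i\bar j}|^2\ge0 .
\end{equation}

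Since $e^{u/2}=e^{G/2}|\xi|^s|g|^3$ and $g$ is divisible by $\xi$, the function $W$ tends to $0$ along $\{g=0\}$. On $\{r=2R\}$ we have $W\le C(R^{-2}+\lambda)$ by Lemma \ref{lem:reg}. By the maximum principle, the same bound holds on $B_{2R}$. Near $z_0$ the function $u$ is bounded, so $|\nabla u|^2\le C(R^{-2}+\lambda)$ there. Subtracting the function $u$ for $q=1$ from the one for $q=q_j$, we obtain the same bound for $|\nabla q_j|^2$. Thus
\[
\tr_\vp\omega\le C(1+L)\quad\text{near }z_0 .
\]
This proves the lemma if $L$ is bounded.

Suppose $L\to\infty$, and take $q=1$. Given $x$ near $z_0$, work on a ball around $x$ of fixed small radius in the rescaled coordinates $z$. Put $b=-c_0R^2|z-z(x)|^2$, with $c_0$ so small that $\ddb b\ge-\omega/2$. By \eqref{ric} and the Chern--Lu inequality,
\[
\Delta_\vp\log\tr_\vp\omega\ge-C(|u_{i\bar j}|+\lambda+R^{-2}\tr_\vp\omega).
\]
Combining this with \eqref{W} and $\Delta_\vp\vp=m-\tr_\vp\omega$, we find for large $L$ that
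\[
Q:=\log\tr_\vp\omega+W/\lambda-\lambda\vp+\lambda b
\quad\text{satisfies}\quad
\Delta_\vp Q\ge\tfrac14\lambda\tr_\vp\omega-C\lambda .
\]
The functions $W/\lambda$ and $\lambda\vp$ are bounded on the ball. Hence $Q\le C$ at an interior maximum, and $Q\le C+\log L-c_0L\le C$ on the boundary. Evaluating at $x$ bounds $\tr_\vp\omega(x)$.
\end{proof}

\subsection{An energy estimate}
Lemma \ref{lem:C2} gives no control on $B_{\delta R}$, where volume might concentrate. We exclude this by convexity.

\begin{lemma}\label{lem:energy}
Suppose that $L$ is bounded. For suitable constants $\delta>0$ and $\nu>2$, put $R_1=\nu R$ and $w_0=\delta(r^2-r^4/4R_1^2)$. Then
\[
\int_{B_R}i\partial(\vp-w_0)\wedge\db(\vp-w_0)\wedge\omega_\vp^{m-1}\le CR^{2m+2}.
\]
\end{lemma}

\begin{proof}
Put
\[
w=c+\eta(r/R_1)\,w_0+(1-\eta(r/R_1))(\vp-c),\qquad f=\vp-w,
\]
so that $f=0$ on $\{r\ge2R_1\}$. We take $\delta$ and $\ve$ small and $\nu$ large, in a way that depends only on $(X,\omega)$. By Lemma \ref{lem:out} and \eqref{in1} we can arrange that
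\[
\omega/2\le\omega_w\le2\omega,\qquad f\le\kappa R_1^2/4\ \text{ on }X,\qquad|f|\le\kappa R_1^2/4\ \text{ on }\{r\ge R\}.
\]

We have $P(\omega_w)=s\tr_w\theta-\Delta_w\log(\omega_w^m/\omega^m)+\lambda\Delta_ww$. In the Euclidean metric,
\[
-\Delta^2w_0=\frac{\delta m(m+1)}{2R_1^2},\qquad\Delta w_0\ge\frac{\delta(m-1)}2\quad(r\le R_1).
\]
The nonlinear terms in $P(\omega_w)$ carry an extra factor $\delta$, and the deviation from the Euclidean structure contributes $O(r^{-7/2})$. On $\{R_1\le r\le2R_1\}$ we use Lemma \ref{lem:reg}. For small $\delta$ we obtain
\begin{equation}\label{Pw}
\begin{aligned}
P(\omega_w)&\ge c_0R^{-2}-Cr^{-7/2}&&\text{on }B_{R_1},\\
|P(\omega_w)|&\le C(R^{-2}+r^{-7/2})&&\text{on }B_{2R_1},
\end{aligned}
\end{equation}
and $P(\omega_w)=0$ elsewhere.

Let $v$ be given by Lemma \ref{lem:conv} for $\alpha_0=\omega_w$, $\alpha_1=\omega_\vp$ and $\rho=4R_1$. Define
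\[
u=f-\kappa R_1^2/2\ \text{ on }B_R,\qquad u=\max(f-\kappa R_1^2/2,\,b_{R_1})\ \text{ on }\{r\ge R\}.
\]
The two definitions agree near $\{r=R\}$, so $u$ is $\omega_w$-psh. It satisfies $u\le0$ and $u\le f+\kappa R_1^2$, and it vanishes on $\{r\ge R_1\}$. Put $y=\kappa R_1^2-v$. By Lemma \ref{lem:conv} and \eqref{in2},
\[
0\le y\le CR^3\ \text{ on }X,\qquad y\le CR^2\ \text{ on }\{r\ge R_1\}.
\]
Lemma \ref{lem:conv} (i) also gives
\[
\int yP(\omega_w)\,\omega_w^m\le\kappa R_1^2\int|P(\omega_w)|\,\omega_w^m\le CR^{2m}.
\]
Inserting \eqref{Pw}, we get
\[
c_0R^{-2}\int_{B_{R_1}}y\,\omega_w^m\le CR^{2m}+CR^3\cdot R^{2m-7/2}\le CR^{2m}.
\]
Since $f-v\le y$, and $f-v$ vanishes outside $B_{4R_1}$, it follows that $\int(f-v)\,\omega_w^m\le CR^{2m+2}$. Now apply Lemma \ref{lem:conv} (ii).
\end{proof}

\subsection{The limit of the rescaled solutions}
If $L$ is bounded, then $(\vp-c)/R^2$ converges smoothly on compact subsets of $\CC^m\setminus\{0\}$ to a function $\vp_\infty$. Indeed, it is bounded on $\{|z|=1\}$, locally bounded above by Lemma \ref{lem:out} and \eqref{in1}, and has locally bounded Laplacian by Lemma \ref{lem:C2}. So it is locally bounded by Harnack's inequality, and Lemma \ref{lem:reg} applies. If $L\to\infty$, then \eqref{in1} and Lemma \ref{lem:C2} show that it converges in $C^1_{\rm loc}$ to $\vp_\infty=0$.

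In both cases $\Phi=|z|^2+\vp_\infty$ extends to a psh function on $\CC^m$ which is smooth off the origin. So its Monge--Amp\`ere products are defined on $\CC^m$ \cite[Chapter III]{Dem}. Put $T=(\ddb\Phi)^{m-1}$.

\begin{lemma}\label{lem:atom}
The measures $(\ddb\Phi)^m$ and $\ddb\log|z|\wedge T$ have no atom at the origin.
\end{lemma}

\begin{proof}
We may assume that $L$ is bounded. By Lemma \ref{lem:energy} and Fatou's lemma, the integral of $i\partial\Phi\wedge\db\Phi\wedge T$ over $\{0<|z|<1\}$ is finite. Let $\zeta$ be $1$ for $|z|\le\delta$, be $0$ for $|z|\ge1/2$, and be linear in $\log|z|$ in between. Lelong's monotonicity formula gives $\int_{|z|<t}\omega_\euc\wedge T\le Ct^2$ for $t\le1$. Hence $\int i\partial\zeta\wedge\db\zeta\wedge T\le C/|\log\delta|$. By the Cauchy--Schwarz inequality,
\[
\int\zeta\,(\ddb\Phi)^m=-\int i\partial\zeta\wedge\db\Phi\wedge T\le C|\log\delta|^{-1/2}.
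\]
So the first measure has no atom. Let $e_j$ be the Lelong number of $(\ddb\Phi)^j$ at the origin. Then $e_{m-1}^2\le e_{m-2}e_m$ by \cite[Lemma 2.1]{DP}. Thus $e_{m-1}=0$, which is the second assertion.
\end{proof}

\begin{lemma}\label{lem:G}
$G\to0$ uniformly on compact subsets of $\CC^m\setminus\{0\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:C2} and the Krylov--Safonov estimate, $G$ converges locally uniformly to a function $G_\infty$. This function tends to $0$ at infinity by Lemma \ref{lem:out}.

Fix $a>0$, and a bounded smooth function $\beta$ on $\RR$ which vanishes on $[-a,a]$ and has $\beta'>0$ elsewhere. Then $\beta(G)$ is supported in $B_{CR}$, where $C$ depends on $a$. Equation \eqref{eq} gives
\begin{equation}\label{dir}
\int\beta'(G)|\nabla G|_\vp^2\,\omega_\vp^m\le C\int_{B_{CR}}|\theta|\,\omega\wedge\omega_\vp^{m-1}.
\end{equation}
For fixed $\delta>0$, the region $\{r\ge\delta R\}$ contributes $O(R^{2m-7/2})$ to the right side. By Lemma \ref{lem:psi}, the rest is at most a constant times
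\[
\int\eta(r/\delta R)\,\ddb\psi\wedge\omega_\vp^{m-1}=\int(\psi-\log R)\,\ddb\eta(r/\delta R)\wedge\omega_\vp^{m-1}.
\]
Off the origin, $R^{2-2m}\omega_\vp^{m-1}$ converges weakly to $T$. So the last integral, divided by $R^{2m-2}$, converges to
\[
\frac1{|\Gamma|}\int\eta(|z|/\delta)\,\ddb\log|z|\wedge T .
\]
This tends to $0$ with $\delta$, by Lemma \ref{lem:atom}. Hence the left side of \eqref{dir} is $o(R^{2m-2})$. It follows that $\int_0^{G_\infty}\sqrt{\beta'}$ is constant, and the constant is zero because of the behavior at infinity. Thus $|G_\infty|\le a$ for every $a>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Suppose not. Then there is a sequence of solutions whose smallest regular radii $R$ tend to infinity. By minimality, there are points $x$ with $r(x)=R$ and $\ms N(x)=\ve$. We show that $\ms N(x)\to0$. By Lemma \ref{lem:G} we already know that $G(x)\to0$.

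Suppose first that $L\to\infty$, and rescale at $x$ to the metric $\lambda\omega$. By Lemmas \ref{lem:reg}, \ref{lem:C2} and \ref{lem:G}, the functions $\lambda\vp$ converge smoothly to a bounded function $h$ on $\CC^m$ with
\[
\omega_\euc+\ddb h>0,\qquad(\omega_\euc+\ddb h)^m=e^h\omega_\euc^m .
\]
The Omori--Yau maximum principle, applied to $h$ and $-h$, gives $h=0$. Hence $\ms N(x)\to0$.

Suppose next that $L\to L_\infty<\infty$. By Lemmas \ref{lem:atom} and \ref{lem:G}, there is a constant $c'$ such that
\[
(\ddb\Phi)^m=e^{c'+L_\infty\vp_\infty}\omega_\euc^m\quad\text{on all of }\CC^m .
\]
Near infinity, $d\vp_\infty\in L^{6m}$ by \eqref{Lp}, and $\Delta\vp_\infty$ is bounded. So $d\vp_\infty\to0$ at infinity.

For $a\in\CC^m$ and $\delta>0$ consider the psh function $\Psi(z)=|z|^2+\vp_\infty(z+a)-\delta$. The set $\{\Phi<\Psi\}$ is bounded, say inside $\{|z|<\rho/2\}$, and $(\ddb\Psi)^m\ge(\ddb\Phi)^m$ on it. We claim that it is empty. Otherwise put $\Psi'=\Psi+\delta'(|z|^2-\rho^2)$, with $\delta'>0$ small and generic. In the ball $\{|z|<\rho\}$, the set $\{\Phi<\Psi'\}$ has positive measure and $\{\Phi=\Psi'\}$ is a null set. Since $(\ddb\Phi)^m$ has no atom, $\max(\Phi,\Psi')$ has strictly larger Monge--Amp\`ere mass on this ball than $\Phi$. But the two functions agree near the boundary, which contradicts Stokes' theorem.

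Letting $\delta\to0$ gives $\vp_\infty(z)\ge\vp_\infty(z+a)$ for all $a$, so $\vp_\infty$ is constant. Hence $\ms N(x)\to0$ in this case too.
\end{proof}

\subsection{Solving the equation}
We use the following theorem of Chen and Cheng \cite[Theorem 1.2]{CC}. On a compact K\"ahler manifold, suppose that $\Delta_\vp F=\tr_\vp\Theta-h$, where $F$ is the logarithm of the volume ratio, $\Theta$ is a smooth real $(1,1)$-form and $h$ is a function. Then, for every $q<\infty$, the norms $\|\vp-\sup\vp\|_{W^{4,q}}$ and $\|F\|_{W^{2,q}}$ are bounded in terms of $q$, the background metric, $\sup|\Theta|$, $\sup|h|$ and an upper bound for $\int Fe^F$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that all solutions $\omega_\vp$ are uniformly equivalent to $\omega$, with uniformly bounded derivatives. Take $R=R_0$, so that $L\le\Lambda R_0^2$. On $\{r\ge2R_0\}$ the claim follows from Lemma \ref{lem:reg}. Extend $\omega$ from $B_{8R_0}$ to a K\"ahler form $\omega_Y$ on $Y$, and consider the K\"ahler potential $\eta(r/2R_0)(\vp-c)$ on $Y$. It satisfies an equation of the above type with $\Theta=s\Ric(\omega_Y)-\lambda\omega_Y$. Here $h=-m\lambda$ on $B_{2R_0}$, and $h$ is uniformly bounded elsewhere. The entropy $\int Fe^F$ is bounded by \eqref{in2} and Lemma \ref{lem:psi} (ii). The theorem of Chen and Cheng and Schauder estimates now give the claim.

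Next we solve \eqref{eq} for all $s<1$. Let $\dot H^1$ be the completion of $C_c^\infty$ for the norm $\|dv\|_2$, and put $\ms W=(\dot H^1)^*\cap H^{k-3}$. Consider the map
\[
(s,\vp)\longmapsto P(\omega_\vp)\,\omega_\vp^m=m(s\theta-\ddb G)\wedge\omega_\vp^{m-1}.
\]
It is smooth on the set where $\vp\in\ms V$ and $\omega_\vp>0$, with values in $\ms W$. Indeed, $\theta\wedge\omega^{m-1}\in(\dot H^1)^*$ by Hardy's inequality, as $\tau>m-1$, and every other term is the differential of an $L^2$ form.

At a solution, the negative of the linearization in $\vp$ is the symmetric operator with quadratic form
\[
\int\bigl(|\db\nabla^{1,0}v|^2+\chi_{i\bar j}v_{\bar i}v_j\bigr)\,\omega_\vp^m,
\]
as in the compact case \cite{Ch18}. Since $\chi\ge(1-s)\omega$, this form dominates $\|\nabla^2v\|_2^2+\|dv\|_2^2$. By the Lax--Milgram lemma and elliptic regularity, the linearization is an isomorphism $\ms V\to\ms W$. The first paragraph shows that its inverse is uniformly bounded for $s\le s_*<1$.

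So the implicit function theorem gives a path of solutions $\vp_s$ starting from $\vp_0=0$. The $s$-derivative of our map is $m(\theta-\Lambda\ddb\vp)\wedge\omega_\vp^{m-1}$. Hence $\|\dot\vp_s\|_{\ms V}\le C(s_*)(1+\|\vp_s\|_{\ms V})$ for $s\le s_*$. By Gronwall's inequality the path continues to all of $[0,1)$.

Finally let $s\to1$. After subtracting constants, a subsequence of $\vp_s$ converges smoothly on compact sets to a function $\vp$. The metric $\omega_\vp$ is uniformly equivalent to $\omega$, and it is scalar-flat since $\chi\to0$ and $\lambda\to0$.

It remains to check the decay. In the limit, $F$ differs from $\lim G=O(r^{-3/2})$ by a constant. The constant is zero because $F\in L^{3m/2}$ by \eqref{Lp}. By Lemma \ref{lem:reg}, the linear equation $a^{i\bar j}\vp_{i\bar j}=F$ has coefficients with scale-invariant bounds. So \eqref{Lp} and interior estimates on annuli give $\nabla^j\vp=O(r^{2/3-j})$ for $j\ge1$. Now let $\tau'<\min(\tau,2m-2)$. The barrier $r^{-\tau'}$ for the equation $\Delta_\vp F=\tr_\vp\theta$, together with Schauder estimates, gives $\nabla^jF=O(r^{-\tau'-j})$. Iterating the weighted Schauder estimates for $\Delta_\omega\vp=F+O(|\ddb\vp|^2)$ gives $\nabla^j\ddb\vp=O(r^{-\tau'-j})$.
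\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aff}]
By \cite{Hon14}, $X$ has an ALE K\"ahler metric $\omega$. We have $X=\mathbb F\setminus\Sigma$, where $\mathbb F$ is a rational ruled surface and $\Sigma$ is a section with $\Sigma^2=n$. By the Hodge index theorem, a compact curve in $X$ would be the negative section of $\mathbb F$, and then $X$ would be a line bundle. So $E$ is empty, $X$ is minimal, and the function $\psi$ of Lemma \ref{lem:psi} is smooth.

For every real $t$, the form $\omega+t\theta+A\,\ddb\psi$ is therefore an ALE K\"ahler metric if $A$ is large. The class $c_1(X)$ takes the value $2-n\neq0$ on a generator of $H_2(X,\mathbb Z)$, so these metrics represent all of $H^2(X,\RR)$. Theorem \ref{thm:main} applies to each of them. By the mass formula of Hein and LeBrun \cite{HL}, a scalar-flat metric whose class takes the value $a$ on this generator has mass $(2-n)a/3\pi n$.
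\end{proof}

\section{K\"ahler classes without scalar-flat metrics}\label{s:non}
In this section $m=2$. The compact curves $E_j$ of $X$ form a simple normal crossing divisor with negative definite intersection form. For a divisor $Z$ supported on them, choose a Hermitian metric on $\ms O(Z)$ such that the canonical section has $|s_Z|=1$ outside a compact set. Its curvature $\Theta_Z$ is compactly supported, and $\ddb\log|s_Z|^2=2\pi[Z]-\Theta_Z$.

\begin{lemma}\label{lem:cone}
Let $\Theta$ be a compactly supported closed real $(1,1)$-form with $\int_{E_j}(\omega+\Theta)>0$ for all $j$. Then $\omega+\Theta+\ddb g>0$ for some $g\in C_c^\infty(X)$.
\end{lemma}

\begin{proof}
The class of $\omega+\Theta$ is K\"ahler on each component of $E$, and hence on a neighborhood of $E$ \cite[Proposition 3.3]{DPa}. So there is $g_1\in C_c^\infty(X)$ with $\omega+\Theta+\ddb g_1>0$ near $E$. Let $\psi_1$ be the regularized maximum of $\psi$ and a very negative constant. Then $g=g_1+A\,\eta(r/\rho)(\psi_1-\log\rho)$ works if first $A$ and then $\rho$ is chosen large.
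\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surf}]
If $b(X)<1$, then $(X,N)$ is klt, and (i) follows from Theorem \ref{thm:main}.

For (ii), write $N=\sum b_jE_j$, summing over its components, with $b_1>1$. Let $\Sigma$ be the reduced support of $N$. By negative definiteness there is an effective integral divisor $Z$ with support $\Sigma$, such that $Z\cdot E_j<0$ for every component of $\Sigma$ and $|Z\cdot E_1|$ is much larger than the other $|Z\cdot E_j|$. Since $(K_X+N)\cdot Z=0$, we get
\[
(K_X+\Sigma)\cdot Z=\sum(1-b_j)\,E_j\cdot Z>0 .
\]
Consider the K\"ahler classes $[\omega]$ which satisfy
\begin{equation}\label{bad}
\int_\Sigma\omega<\pi(K_X+\Sigma)\cdot Z,\qquad\int_{E'}\omega>2\pi Z\cdot E'
\end{equation}
for all irreducible compact curves $E'$. These conditions are open. They can be satisfied because, by Lemma \ref{lem:cone}, the areas of the compact curves can be any positive numbers. Suppose that a scalar-flat ALE metric $\omega$ satisfies \eqref{bad}. By Lemma \ref{lem:conv} with $\chi=0$ and $\lambda=0$, we have $\ms M(\omega,\omega_f)\ge0$ for all compactly supported K\"ahler potentials $f$. We will contradict this.

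By Lemma \ref{lem:cone} there is $g\in C_c^\infty(X)$ with $\omega':=\omega-\Theta_Z+\ddb g>0$. Put
\[
h=\log|s_Z|^2+g,\qquad f_t=\log\frac{e^h+e^{-t}}{1+e^{-t}},\qquad\vartheta=\frac{e^h}{e^h+e^{-t}}.
\]
For $t\ge0$ the functions $f_t$ are smooth, supported in a fixed compact set and bounded in $L^1$. On $\Sigma$ they equal $-t+O(1)$. The forms
\[
\omega_t:=\omega+\ddb f_t=(1-\vartheta)\omega+\vartheta\omega'+\vartheta(1-\vartheta)\,i\partial h\wedge\db h
\]
are K\"ahler. The last term has rank one, so $\omega_t^2\le C|s_\Sigma|^{-2}\omega^2$. Put $\Theta=\Theta_\Sigma-\theta$, which represents $2\pi(K_X+\Sigma)$. The entropy formula for the K-energy \cite{Ch00b} gives
\begin{align*}
\ms M(\omega,\omega_t)&=\int\log\frac{\omega_t^2}{\omega^2}\,\omega_t^2-\int f_t\,\theta\wedge(\omega+\omega_t)\\
&\le C-\int\log|s_\Sigma|^2\,(\omega_t^2-\omega^2)-\int f_t\,\theta\wedge(\omega+\omega_t)\\
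&=4\pi t\int_\Sigma\omega+\int f_t\,\Theta\wedge(\omega+\omega_t)+O(1)\\
&=4\pi t\int_\Sigma\omega-\int i\partial f_t\wedge\db f_t\wedge\Theta+O(1).
\end{align*}
Now $\partial f_t=\vartheta\,\partial h$. The mass of $\vartheta(1-\vartheta)\,i\partial h\wedge\db h$ is at most that of $\omega_t$ on a fixed compact set, so it is bounded. Therefore, up to bounded terms, the last integral equals
\[
\int i\partial f_t\wedge\db h\wedge\Theta=-\int f_t\,(2\pi[Z]+\omega'-\omega)\wedge\Theta=4\pi^2t\,(K_X+\Sigma)\cdot Z+O(1).
\]
By \eqref{bad}, $\ms M(\omega,\omega_t)\to-\infty$, which is a contradiction.

For the example, blow up the origin of $\CC^2$, then five distinct points of the exceptional curve, and then a general point of each of the five new curves. The compact curves are a $(-6)$-curve $E_0$, five $(-2)$-curves $E_j$ meeting $E_0$, and five $(-1)$-curves $F_j$ meeting $E_j$. The divisor $N=\frac87E_0+\frac47\sum_{j=1}^5E_j$ satisfies
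\[
(K_X+N)\cdot E_0=(K_X+N)\cdot E_j=0,\qquad(K_X+N)\cdot F_j=-\tfrac37 .
\]
Hence $b(X)=8/7$.
\end{proof}

Combined with Yao's uniqueness theorem \cite{Yao}, which was not used above, Theorem \ref{thm:main} shows that on a manifold of Fano type the scalar-flat K\"ahler ALE metrics asymptotic to a fixed Euclidean metric are parametrized exactly by their K\"ahler classes. The Fano type hypothesis entered the proof only through \eqref{in2}. When $b(X)=1$, which happens if five is replaced by four in the example, the corresponding volume bound just fails to be integrable. We expect existence in every K\"ahler class in this case too, but our argument does not give it.

\end{document}
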